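\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Higher order Lane-Emden equations on manifolds]{Liouville type theorem for higher order Lane-Emden equations on manifolds with nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper deals with the higher order Lane-Emden equations
\begin{equation*}
(-\Delta)^{m}u=u^{p}\qquad\text{in }M,
\end{equation*}
where $M$ is a complete $n$-dimensional Riemannian manifold with nonnegative Ricci curvature. For every $m\geq1$, we show that zero is the only nonnegative classical solution if $n>2m$ and $1<p<\frac{n+2m}{n-2m}$, or if $n\leq2m$ and $p>1$ (Theorem \ref{T1}). Nothing is assumed about the growth of $u$ or the signs of $(-\Delta)^{j}u$. To our knowledge, the full range was known only for $m=1$ and $m=2$. The result extends to the integral equations of every real order. At the critical exponent, a positive solution of finite energy exists only if $M$ is isometric to $\R^{n}$.
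\end{abstract}
\maketitle
{\small {\bf Keywords:} Higher order Lane-Emden equations; Liouville theorem; Nonnegative Ricci curvature; Super poly-harmonic properties; Li-Yau inequality.

{\bf 2020 MSC} Primary: 35B53; Secondary: 35J30, 53C21, 58J35.}

\section{Introduction}

Let $M$ be a complete, connected, noncompact Riemannian manifold without boundary, of dimension $n\geq2$, with $\Ric\geq0$. The subject of this paper is the problem
\begin{equation}\label{PDE}
\begin{cases}
(-\Delta)^{m}u=u^{p} & \text{in } M,\\
u\geq0 & \text{in } M,
\end{cases}
\end{equation}
where $m\geq1$ is an integer, $p>1$ and $u\in C^{2m}(M)$. (On a compact manifold, integration gives $u\equiv0$ at once.)

Denote by $H_{t}(x,y)$ the heat kernel of $M$ and by $P_{t}$ the heat semigroup. For real $\alpha>0$, the Lane-Emden equation of order $\alpha$ has the integral form
\begin{equation}\label{IE}
u(x)=\frac{1}{\Gamma(\frac{\alpha}{2})}\int_{0}^{\infty}t^{\frac{\alpha}{2}-1}P_{t}(u^{p})(x)\,dt,\qquad x\in M.
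\end{equation}
When $M=\R^{n}$ and $\alpha<n$, the right-hand side is the Riesz potential of $u^{p}$. As in \cite{CDQ}, the order $\alpha=n$ is called critical. We put
\[
p_{s}(\alpha):=\frac{n+\alpha}{n-\alpha}\quad\text{if }\alpha<n,\qquad p_{s}(\alpha):=+\infty\quad\text{if }\alpha\geq n.
\]

In $\R^{n}$, the absence of nontrivial solutions of \eqref{PDE} for $1<p<p_{s}(2m)$ is well understood. It is due to Gidas and Spruck \cite{GS} for $m=1$ (see also Chen and Li \cite{CL}), to Lin \cite{Lin} for $m=2$ and $n>4$, and to Wei and Xu \cite{WX} for all $2m<n$. Chen, Dai and Qin \cite{CDQ} treated the critical order $2m=n$, with a Hardy weight. Representation formulae and further results can be found in \cite{CDM,NY}. Very recently, a proof of the Lane-Emden conjecture for systems was announced in \cite{OA}, and fractional and poly-harmonic versions followed in \cite{MW,Le}. When $m\geq3$ and $p$ is close to $p_{s}(2m)$, the available proofs use reflections or parallel lines, which a general manifold does not have.

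On manifolds with $\Ric\geq0$, the case $m=1$ is already contained in \cite{GS}, where it is derived from the Bochner formula. The case $m=2$, $n\geq5$ was settled in 2025 by Ma, Wu and Wu \cite{MWW}, by means of a differential identity and a second order estimate adapted to the bi-Laplacian. For $m=1$ and $p=p_{s}(2)$, a positive solution forces $M$ to be Euclidean under additional hypotheses such as finite energy, decay or low dimension; see Catino and Monticelli \cite{CM}, Fogagnolo, Malchiodi and Mazzieri \cite{FMM}, and Ciraolo, Farina and Polvara \cite{CFP}. For $m\geq3$, we know of no result on such manifolds that reaches the exponent $p_{s}(2m)$.

Our main theorem covers all orders and all dimensions.

\begin{thm}\label{T1}
Let $m\geq1$ and $1<p<p_{s}(2m)$. If $u\in C^{2m}(M)$ solves \eqref{PDE}, then $u\equiv0$.
\end{thm}

We deduce it from a statement for arbitrary real order.

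\begin{thm}\label{T2}
Let $\alpha>0$ and $1<p<p_{s}(\alpha)$. If $u\in C(M)$ is a nonnegative solution of \eqref{IE}, then $u\equiv0$.
\end{thm}

At the endpoint, the same argument gives rigidity.

\begin{thm}\label{T3}
Let $0<\alpha<n$ and $p=p_{s}(\alpha)$. If \eqref{IE} has a positive solution $u\in C(M)\cap L^{p+1}(M)$, then $M$ is isometric to $\R^{n}$. In particular, this holds if $n>2m$, $p=p_{s}(2m)$ and \eqref{PDE} has a positive solution in $L^{p+1}(M)$.
\end{thm}

\begin{rem}
The range in Theorem \ref{T1} is optimal, since \eqref{PDE} has positive solutions in $\R^{n}$ for every $p\geq p_{s}(2m)$ (see \cite{NY}). In Theorem \ref{T3}, $u$ is then a standard bubble by the classification of Chen, Li and Ou \cite{CLO}. We do not know whether the assumption $u\in L^{p+1}(M)$ can be dropped.
\end{rem}

We start from the scheme of \cite{CDQ}. There, averaging turns the equation into a chain of ordinary differential equations, the chain gives the super poly-harmonic properties, and these lead to an iterated Green potential that diverges at the critical order. Spherical averages do not commute with $\Delta$ on $M$, so we average against the heat kernel instead (Lemma \ref{L1}). This yields \eqref{IE} and settles the case $\alpha\geq n$.

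For $\alpha<n$ we need a replacement for the Pohozaev identity. Given a bounded open set $A$, let $\sigma_{A}$ be the measure obtained by sweeping the volume of $A$ onto $\partial A$. We prove that any two bounded open sets satisfy (see Lemma \ref{L3})
\begin{equation*}
\int P_{t}\one_{B}\,d\sigma_{A}+\int P_{t}\one_{A}\,d\sigma_{B}\geq\Big(1-\frac{2t}{n}\frac{d}{dt}\Big)\int_{B}P_{t}\one_{A}\,dx,\qquad t>0.
\end{equation*}
Concentric balls in $\R^{n}$ give equality. When $A$ and $B$ shrink to points, one recovers the inequality $\partial_{t}H_{t}\geq-\frac{n}{2t}H_{t}$ of Li and Yau \cite{LY}. The order of the equation enters only through an integration in $t$, which is why all orders can be handled together.

The plan of slicing the source $u^{p}$ into superlevel sets, and of comparing the slices in pairs inside a localized virial inequality, is taken from \cite{OA}. There the comparison is between intervals on parallel lines, in the spirit of continuous Steiner symmetrization \cite{Br}. The new ingredients here are the inequality above and its proof, by a Li-Yau type estimate on $M\times\R^{2}$ (Lemma \ref{L2}). The Bochner computation in that proof is modeled on \cite{LY,BL}.

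Throughout, constants $C>0$ depend only on $n$, $p$ and the order of the equation. Constants $C_{\eps}$ depend also on $\eps$. Both may change between occurrences.

\section{Proof of Theorems \ref{T1} and \ref{T2}}

We write $d$ for the distance, $B_{r}(x)$ for geodesic balls and $|A|$ for volume. We use the following standard consequences of $\Ric\geq0$ (see \cite{SY,LY,Da,BL,CC}).

\begin{itemize}
\item[(a)] $|B_{R}(x)|\leq(R/r)^{n}|B_{r}(x)|$ for $r\leq R$, $|B_{R}(x)|\leq CR^{n}$, and $|M|=\infty$.
\item[(b)] With $d=d(x,y)$, and with derivatives taken in either variable,
\[
H_{t}(x,y)\geq\frac{e^{-d^{2}/3t}}{C|B_{\sqrt{t}}(x)|},\qquad
H_{t}+\sqrt{t}\,|\nabla H_{t}|+t|\Delta H_{t}|\leq\frac{Ce^{-d^{2}/5t}}{|B_{\sqrt{t}}(x)|}.
\]
\item[(c)] $P_{t}1=1$, the function $t\mapsto t^{n/2}H_{t}(x,y)$ is nondecreasing, and $|\nabla P_{t}h|\leq P_{t}|\nabla h|$ for $h\in C_{c}^{\infty}(M)$. A bounded supersolution of the heat equation with nonnegative initial values is nonnegative. The last statement also holds on $M\times\R^{2}$.
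\item[(d)] For every ball $B_{r}(x)$ there is $\eta\in C_{c}^{\infty}(B_{2r}(x))$ with $0\leq\eta\leq1$, $\eta=1$ on $B_{r}(x)$ and $r|\nabla\eta|+r^{2}|\Delta\eta|\leq C$.
\end{itemize}
By (a) and (b), functions $h$ and vector fields $Z$ with compact support satisfy
\begin{equation}\label{L1bounds}
\|P_{t}\Delta h\|_{L^{1}}\leq Ct^{-1}\|h\|_{L^{1}},\qquad\|P_{t}\dv Z\|_{L^{1}}\leq Ct^{-\frac12}\|Z\|_{L^{1}}.
\end{equation}

The first lemma reduces Theorem \ref{T1} to Theorem \ref{T2}.

\begin{lem}[Super poly-harmonic properties]\label{L1}
Let $p>1$ and let $u\in C^{2m}(M)$ solve \eqref{PDE}. Then $(-\Delta)^{j}u\geq0$ for $j=1,\dots,m-1$, and $u$ solves \eqref{IE} with $\alpha=2m$.
\end{lem}

\begin{proof}
Put $u_{j}:=(-\Delta)^{j}u$ for $0\leq j\leq m$, and $\theta:=\frac{2m}{p-1}$. For $\eta\in C_{c}^{\infty}(M)$ and $j\leq m-1$ we have
\begin{equation}\label{comm}
\Delta(\eta u_{j})=-\eta u_{j+1}+e_{j},\qquad e_{j}:=2\dv(u_{j}\nabla\eta)-u_{j}\Delta\eta,
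\end{equation}
and hence
\begin{equation}\label{duh}
\eta u_{j}-P_{t}(\eta u_{j})=\int_{0}^{t}P_{t'}(\eta u_{j+1}-e_{j})\,dt'.
\end{equation}

\textbf{\emph{Step 1.}} We claim that, for all $x\in M$ and $r>0$,
\begin{equation}\label{avg}
N(x,r):=\sum_{j=0}^{m}\frac{r^{\theta+2j}}{|B_{r}(x)|}\int_{B_{r}(x)}|u_{j}|\leq C.
\end{equation}
We first show that, for every $\eps>0$,
\begin{equation}\label{absorb}
N(x,r)\leq\eps N(x,2^{m}r)+C_{\eps}.
\end{equation}
Multiplying the metric by $r^{-2}$ and $u$ by $r^{\theta}$ preserves \eqref{PDE} and the condition $\Ric\geq0$. So we may take $r=1$. With all balls centered at $x$, let
\[
S:=\sum_{j=0}^{m}\int_{B_{2^{m}}}|u_{j}|,\qquad X_{j}:=\int_{B_{2^{m-j}}}|u_{j}|.
\]
Since $u_{m}=u^{p}$, Young's inequality gives $X_{0}\leq\eps S+C_{\eps}|B_{1}|$.

For $1\leq j\leq m-1$, let $\eta$ be the cut-off function in (d) for $B_{2^{m-j}}$, and let $0<t\leq1$. By \eqref{duh} and \eqref{L1bounds}, $\|\eta u_{j}-P_{t}(\eta u_{j})\|_{L^{1}}\leq C\sqrt{t}\,S$. By \eqref{comm} for the index $j-1$ and \eqref{L1bounds}, $\|P_{t}(\eta u_{j})\|_{L^{1}}\leq Ct^{-1}X_{j-1}$. Therefore
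\[
X_{j}\leq C\sqrt{t}\,S+Ct^{-1}X_{j-1}.
\]
For $j=m$ we use the sign of $u_{m}$. With the cut-off function for $B_{1}$,
\[
X_{m}\leq\int\eta u_{m}=-\int u_{m-1}\Delta\eta\leq CX_{m-1}.
\]
By induction on $j$, choosing $t$ small at each stage, every $X_{j}$ is at most $\eps S+C_{\eps}|B_{1}|$ for every $\eps>0$. Together with (a), this proves \eqref{absorb}.

We now absorb the first term of \eqref{absorb} by the covering argument of Simon \cite{Si}. Fix a ball $\Omega$ and let $N_{\Omega}:=\sup\{N(x,r):B_{4r}(x)\subset\Omega\}$. This is finite because the $u_{j}$ are continuous. If $B_{4r}(x)\subset\Omega$, cover $B_{r}(x)$ by at most $C$ balls of radius $2^{-m-1}r$ with centers $y_{i}\in B_{r}(x)$. Since $B_{2r}(y_{i})\subset\Omega$, (a) and \eqref{absorb} give
\[
N(x,r)\leq C\sum_{i}N(y_{i},2^{-m-1}r)\leq C\eps\sum_{i}N\big(y_{i},\tfrac r2\big)+C_{\eps}\leq C\eps N_{\Omega}+C_{\eps}.
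\]
For small $\eps$ we get $N_{\Omega}\leq C$. As $\Omega$ is arbitrary, \eqref{avg} follows.

\textbf{\emph{Step 2.}} Summing over dyadic annuli and using (a), (b) and \eqref{avg}, we obtain
\begin{equation}\label{decay}
P_{t}|u_{j}|\leq Ct^{-j-\frac{\theta}{2}},\qquad0\leq j\leq m.
\end{equation}
Fix $x$ and $t$, and use in \eqref{duh} the cut-off function for $B_{R}(x)$. Then $e_{j}$ vanishes in $B_{R}(x)$. By (b) and \eqref{avg}, $\sup_{0<t'\leq t}|P_{t'}e_{j}(x)|\to0$ as $R\to\infty$. Thus the heat averages satisfy the chain
\[
u_{j}(x)-P_{t}u_{j}(x)=\int_{0}^{t}P_{t'}u_{j+1}(x)\,dt',\qquad 0\leq j\leq m-1.
\]
Letting $t\to\infty$ and using \eqref{decay}, we find $u_{j}=\int_{0}^{\infty}P_{t}u_{j+1}\,dt$. Since $u_{m}\geq0$, descending induction shows that all $u_{j}$ are nonnegative. We may therefore compose these $m$ formulae by Tonelli's theorem, which gives $u=\frac{1}{(m-1)!}\int_{0}^{\infty}t^{m-1}P_{t}(u^{p})\,dt$.
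\end{proof}

It remains to prove Theorem \ref{T2}. Suppose that $u\in C(M)$ is a nonnegative solution of \eqref{IE} with $u\not\equiv0$. Write
\[
f:=u^{p},\qquad\gamma:=\frac{\alpha}{2},\qquad\theta:=\frac{\alpha}{p-1}.
\]
We distinguish two cases according to the order.

\emph{Case i)} $\alpha\geq n$. By (c), $P_{t}f(x)\geq t^{-n/2}P_{1}f(x)>0$ for $t\geq1$. Hence
\[
u(x)\geq\frac{P_{1}f(x)}{\Gamma(\gamma)}\int_{1}^{\infty}t^{\frac{\alpha-n}{2}-1}\,dt=+\infty,
\]
which is impossible.

\emph{Case ii)} $\alpha<n$. We need two lemmas about the heat flow of sets. They do not involve $u$.

Let $A$ be a bounded open set. If $\partial A$ is smooth, let $\tau_{A}$ be its torsion function:
\[
-\Delta\tau_{A}=1\ \text{ in }A,\qquad\tau_{A}=0\ \text{ on }M\setminus A.
\]
In general, let $\tau_{A}$ be the increasing limit of the torsion functions of a smooth exhaustion of $A$. By the maximum principle, $\tau_{A}$ is bounded, does not depend on the exhaustion, increases with $A$, and is continuous along increasing unions. Define the distribution
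\[
\sigma_{A}:=\one_{A}+\Delta\tau_{A}.
\]
For smooth $A$, it is $|\nabla\tau_{A}|$ times the surface measure of $\partial A$. Passing to the limit, we see that for every bounded open set
\begin{equation}\label{sigma}
\sigma_{A}\ \text{is a nonnegative measure on }\partial A\text{ with total mass }|A|.
\end{equation}

We add a variable $\xi\in\R^{2}$ and put $s:=\frac{|\xi|^{2}}{2n}$. The symbols $\nabla$, $\dv$ and $\Delta$ continue to refer to $M$ only. On radial functions of $\xi$ we have $\Delta_{\xi}=\frac{2}{n}(s\partial_{s}^{2}+\partial_{s})$. Let
\[
\cL:=\partial_{t}-\Delta-\Delta_{\xi}
\]
be the heat operator of $M\times\R^{2}$. In the variable $s$, the radial heat kernel of $\R^{2}$ is
\[
k_{t}(s,s')=\frac{n}{2t}\,e^{-\frac{n(s+s')}{2t}}\,I_{0}\Big(\frac{n\sqrt{ss'}}{t}\Big),
\]
where $I_{0}$ is the modified Bessel function. It is positive, bounded by $\frac{n}{2t}$ and smooth in $s,s'\geq0$. Moreover,
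\begin{equation}\label{mom}
\int_{0}^{\infty}k_{t}(s,s')\,ds=1,\qquad\int_{0}^{\infty}s\,k_{t}(s,s')\,ds=s'+\frac{2t}{n}.
\end{equation}
For $A\neq\emptyset$, $x\in M$, $s\geq0$ and $t>0$, define
\begin{equation}\label{aUV}
a(x,s,t):=\int_{A}H_{t}(x,y)\,k_{t}(s,\tau_{A}(y))\,dy,\qquad U:=\int_{s}^{\infty}a\,ds',\qquad V:=\int_{s}^{\infty}U\,ds'.
\end{equation}
These functions are smooth and positive. By \eqref{mom},
\begin{equation}\label{trace}
U(\cdot,0,t)=P_{t}\one_{A},\qquad V(\cdot,0,t)=P_{t}\tau_{A}+\frac{2t}{n}P_{t}\one_{A}.
\end{equation}
Clearly $\cL a=0$. Integrating this equation twice in $s$ gives
\[
U_{t}=\Delta U+\tfrac2n\,sU_{ss},\qquad V_{t}=\Delta V+\tfrac2n(sV_{ss}-V_{s}).
\]
In other words,
\begin{equation}\label{sys}
\cL a=0,\qquad\cL U=\frac{2}{n}\,a,\qquad\cL V=\frac{4}{n}\,U.
\end{equation}

\begin{lem}[A Li-Yau type estimate]\label{L2}
For every nonempty bounded open set $A$,
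\[
Q_{A}:=\Delta V+U-\frac{|\nabla U|^{2}}{a}\geq0\qquad\text{for all }x\in M,\ s\geq0,\ t>0.
\]
\end{lem}

\begin{proof}
\textbf{\emph{Step 1.}} Let $(a,U,V)$ be any smooth solution of \eqref{sys}, and let $\eps\geq0$ be such that $a_{\eps}:=a+\eps>0$. Put
\[
\beta:=\frac{\nabla U}{a_{\eps}},\qquad Q^{\eps}:=\Delta V+U-a_{\eps}|\beta|^{2}.
\]
We claim that
\begin{equation}\label{Boch}
\cL Q^{\eps}=2a_{\eps}\Big(\Big|\nabla\beta+\frac1n\mathrm{Id}\Big|^{2}+|\partial_{\xi}\beta|^{2}+\Ric(\beta,\beta)\Big)-\frac{2\eps}{n}.
\end{equation}
Let $\cL$ act on vector fields through the connection Laplacian. The Bochner formula and \eqref{sys} give $\cL\nabla U=\frac2n\nabla a-\Ric(\nabla U)$. The second differential of $(b,a)\mapsto|b|^{2}/a$ in the direction $(\dot b,\dot a)$ is $\frac2a|\dot b-\frac ba\dot a|^{2}$. Since $\cL a_{\eps}=0$, it follows that
\[
\cL\big(a_{\eps}|\beta|^{2}\big)=\frac4n\langle\beta,\nabla a\rangle-2a_{\eps}\Ric(\beta,\beta)-2a_{\eps}\big(|\nabla\beta|^{2}+|\partial_{\xi}\beta|^{2}\big).
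\]
On the other hand, $\Delta U=\dv(a_{\eps}\beta)$, so \eqref{sys} gives
\[
\cL(\Delta V+U)=\frac4n\Delta U+\frac2n a=\frac4n\langle\beta,\nabla a\rangle+2a_{\eps}\Big(\frac2n\dv\beta+\frac1n\Big)-\frac{2\eps}{n}.
\]
Subtracting, and using $|\nabla\beta|^{2}+\frac2n\dv\beta+\frac1n=|\nabla\beta+\frac1n\mathrm{Id}|^{2}$, we obtain \eqref{Boch}.

\textbf{\emph{Step 2.}} Next we consider smooth initial data. Let $A'\Subset A$ be nonempty, open and smooth, and put $\tau:=\tau_{A'}$. Let $\rho\in C_{c}^{\infty}((0,\infty))$ be nonnegative with integral one. Let $\chi''=\rho$ with $\chi=0$ on $(-\infty,0]$. The function $a_{0}(x,s):=\rho(\tau(x)-s)$ belongs to $C_{c}^{\infty}(A'\times\R^{2})$. Put
\[
a(x,s,t):=\int_{M}\int_{0}^{\infty}H_{t}(x,y)k_{t}(s,s')a_{0}(y,s')\,ds'\,dy,
\]
and define $U$ and $V$ from $a$ as in \eqref{aUV}. Then \eqref{sys} holds.

At $t=0$ we have $U=\chi'(\tau-s)$ and $V=\chi(\tau-s)$. Since $\Delta\tau=-1$ in $A'$, it follows that at $t=0$
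\[
\Delta V+U=a_{0}|\nabla\tau|^{2},\qquad\nabla U=a_{0}\nabla\tau.
\]
Hence $Q^{\eps}\geq0$ at $t=0$ for every $\eps>0$.

The operator $\Delta$ commutes with $P_{t}$ on $C_{c}^{\infty}(M)$, and $|\nabla P_{t}h|\leq P_{t}|\nabla h|$. By \eqref{mom} and the exponential decay of $k_{t}$ in $s$, the functions $U$, $\nabla U$ and $\Delta V$ are therefore bounded and continuous on $M\times\R^{2}\times[0,T]$ for every $T$. The same is true of $Q^{\eps}$. By \eqref{Boch}, $Q^{\eps}+\frac{2\eps}{n}t$ is a supersolution of the heat equation, so it is nonnegative by (c). Since $a>0$ for $t>0$, we may let $\eps\to0$ and obtain $Q^{0}\geq0$ for $t>0$.

\textbf{\emph{Step 3.}} Let $\rho$ concentrate at $0$, and then let $A'$ increase to $A$. For $t>0$, the functions $a,U,V$ remain locally bounded and converge pointwise to those in \eqref{aUV}. By interior parabolic estimates for \eqref{sys}, they converge locally with all derivatives. The limit $a$ is positive, so $Q_{A}\geq0$.
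\end{proof}

We set $Q_{\emptyset}:=0$.

\begin{lem}[An inequality for pairs of sets]\label{L3}
For all bounded open sets $A,B$ and all $t>0$,
\begin{multline}\label{pair}
\int P_{t}\one_{B}\,d\sigma_{A}+\int P_{t}\one_{A}\,d\sigma_{B}-\Big(1-\frac{2t}{n}\frac{d}{dt}\Big)\int_{B}P_{t}\one_{A}\,dx\\
\geq\int_{B}Q_{A}(x,\tau_{B}(x),t)\,dx\geq0.
\end{multline}
\end{lem}

\begin{proof}
By exhaustion, we may assume that $B$ is smooth. Let $a,U,V$ be given by \eqref{aUV}, and put $h(x):=V(x,\tau_{B}(x),t)$. Recall that $V_{s}=-U$ and $V_{ss}=a$, and that $\Delta\tau_{B}=-1$ in $B$. Hence, in $B$,
\[
\Delta h=\Delta V+U-2\langle\nabla U,\nabla\tau_{B}\rangle+a|\nabla\tau_{B}|^{2}=Q_{A}+a\Big|\nabla\tau_{B}-\frac{\nabla U}{a}\Big|^{2}\geq Q_{A},
\]
where $a,U,V,Q_{A}$ and their derivatives are evaluated at $(x,\tau_{B}(x),t)$. On $\partial B$ we have $\tau_{B}=0$ and $\partial_{\nu}\tau_{B}=-|\nabla\tau_{B}|$. The divergence theorem gives
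\[
\int_{B}\Delta h\,dx=\int_{B}\Delta V(x,0,t)\,dx+\int U(\cdot,0,t)\,d\sigma_{B}.
\]
By \eqref{trace} and the definition of $\sigma_{A}$,
\[
\Delta V(\cdot,0,t)=P_{t}\sigma_{A}-P_{t}\one_{A}+\frac{2t}{n}\partial_{t}P_{t}\one_{A}.
\]
By the symmetry of $H_{t}$, the integral $\int_{B}\Delta h\,dx$ is thus the left-hand side of \eqref{pair}.
\end{proof}

We return to the solution $u$. Fix $o\in M$. From now on all balls are centered at $o$, and
\[
E(r):=\int_{B_{r}}u^{p+1},\qquad K_{R}:=\frac{1}{\Gamma(\gamma)}\int_{0}^{R^{2}}t^{\gamma-1}P_{t}\,dt.
\]
Steps 1 and 2 below are valid for every $p>1$.

\textbf{\emph{Step 1.}} We derive universal bounds on averages of $f$. Fix $x$ and let $h(t):=P_{t}f(x)>0$. By (c), $t^{n/2}h(t)$ is nondecreasing. Since $u(x)<\infty$, it follows that $h(t)$ is finite for every $t$. Applying $P_{t}$ to \eqref{IE}, we get
\[
P_{t}u(x)\geq\frac{1}{\Gamma(\gamma)}\int_{0}^{t}(t')^{\gamma-1}h(t+t')\,dt'\geq C^{-1}t^{\gamma}h(t).
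\]
Jensen's inequality gives $h(t)\geq(P_{t}u(x))^{p}$. Therefore
\begin{equation}\label{univ}
P_{t}f\leq Ct^{-\theta p/2}\qquad\text{in }M.
\end{equation}
Note that $\theta p=\theta+\alpha$. From \eqref{IE}, \eqref{univ}, (a) and (b) we deduce
\begin{equation}\label{tail}
0\leq u-K_{R}f\leq CR^{-\theta},\qquad\int_{B_{2R}}f\leq C|B_{R}|\,P_{R^{2}}f(o)\leq CR^{n-\theta p}.
\end{equation}
Define
\[
\Lambda(R):=R^{\alpha}\sup_{B_{2R}}P_{2R^{2}}f,\qquad\omega(R):=\Lambda(R)\int_{B_{2R}}f.
\]
Then
\begin{equation}\label{omega}
\Lambda(R)\leq CR^{-\theta},\qquad\omega(R)\leq CR^{n-\theta(p+1)}.
\end{equation}

\textbf{\emph{Step 2.}} We prove a localized Pohozaev inequality. Let $R\leq r<r'\leq2R$, and put
\[
\zeta(x):=\min\Big\{1,\frac{(r'-d(o,x))_{+}}{r'-r}\Big\},\qquad L:=\frac{R}{r'-r}\geq1,\qquad w:=\zeta^{n}f.
\]
The sets $A_{c}:=\{w>c\}$, $c>0$, are bounded and open, and $w=\int_{0}^{\infty}\one_{A_{c}}\,dc$. Let $I(t):=\int wP_{t}w$.

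Apply \eqref{pair} with $A=A_{c}$ and $B=A_{c'}$, and integrate in $c$ and $c'$. The integrands are measurable because $\tau_{A_{c}}$ is monotone in $c$. The left-hand side becomes
\[
2\int_{0}^{\infty}\!\!\int P_{t}w\,d\sigma_{A_{c}}\,dc-I(t)+\frac{2t}{n}I'(t).
\]
Now multiply by $t^{\gamma-1}/\Gamma(\gamma)$ and integrate over $0<t<R^{2}$. Since $I$ is bounded, an integration by parts gives
\begin{equation}\label{vir}
\Big(1+\frac{\alpha}{n}\Big)\int wK_{R}w+D\leq2\int_{0}^{\infty}\!\!\int K_{R}w\,d\sigma_{A_{c}}\,dc+\frac{2R^{\alpha}}{n\Gamma(\gamma)}I(R^{2}),
\end{equation}
where
\begin{equation}\label{D}
D:=\int_{0}^{R^{2}}\frac{t^{\gamma-1}}{\Gamma(\gamma)}\int_{0}^{\infty}\!\!\int_{0}^{\infty}\!\!\int_{A_{c'}}Q_{A_{c}}(x,\tau_{A_{c'}}(x),t)\,dx\,dc\,dc'\,dt\geq0.
\end{equation}
By (c), $P_{R^{2}}w\leq CP_{2R^{2}}f$. So the last term of \eqref{vir} is at most $C\omega(R)$.

To estimate $K_{R}w$, note that $\zeta$ has Lipschitz constant $L/R$. Thus, for $0<\eps<1$ and all $x,y\in M$,
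\begin{equation}\label{zeta}
\zeta(y)^{n}\leq(1+\eps)\zeta(x)^{n}+C_{\eps}L^{n}R^{-n}d(x,y)^{n}.
\end{equation}
For $t\leq R^{2}$ and $d=d(x,y)$, (a) and (b) give
\[
\frac{d^{n}}{R^{n}}H_{t}(x,y)\leq\frac{C}{|B_{R}(x)|}\Big(\frac{d^{2}}{t}\Big)^{\frac n2}e^{-\frac{d^{2}}{5t}}\leq\frac{C}{|B_{R}(x)|}e^{-\frac{d^{2}}{6R^{2}}}\leq CH_{2R^{2}}(x,y).
\]
Use \eqref{zeta} once as written and once with $x$ and $y$ exchanged. In $B_{2R}$ we obtain
\begin{align}
K_{R}w&\leq(1+\eps)\zeta^{n}u+C_{\eps}L^{n}\Lambda(R),\label{up}\\
(1+\eps)K_{R}w&\geq\zeta^{n}K_{R}f-C_{\eps}L^{n}\Lambda(R).\label{low}
\end{align}
On $\partial A_{c}$ we have $w=c$, and hence $\zeta^{n}u\leq\zeta^{n/p}u=c^{1/p}$. By \eqref{sigma} and \eqref{up},
\begin{align*}
\int_{0}^{\infty}\!\!\int K_{R}w\,d\sigma_{A_{c}}\,dc&\leq\int_{0}^{\infty}\Big((1+\eps)c^{\frac1p}+C_{\eps}L^{n}\Lambda(R)\Big)|A_{c}|\,dc\\
&\leq(1+\eps)\frac{p}{p+1}\int w^{\frac{p+1}{p}}+C_{\eps}L^{n}\omega(R).
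\end{align*}
Inserting this into \eqref{vir}, we arrive at
\begin{equation}\label{main}
\Big(1+\frac{\alpha}{n}\Big)\int wK_{R}w+D\leq(1+\eps)\frac{2p}{p+1}E(r')+C_{\eps}L^{n}\omega(R).
\end{equation}

\textbf{\emph{Step 3.}} We now use $p<p_{s}(\alpha)$. This condition is equivalent to each of the inequalities
\[
\frac{2p}{p+1}<1+\frac{\alpha}{n},\qquad n<\theta(p+1).
\]
On $B_{r}$ we have $\zeta=1$ and $w=f$. So \eqref{low}, \eqref{tail} and \eqref{omega} give
\[
(1+\eps)\int wK_{R}w\geq E(r)-C_{\eps}L^{n}R^{n-\theta(p+1)}.
\]
Fix $\eps$ so small that $\kappa:=(1+\eps)^{2}\frac{2p}{p+1}\cdot\frac{n}{n+\alpha}<1$. Then \eqref{main} and \eqref{omega} yield
\begin{equation}\label{hole}
E(r)\leq\kappa E(r')+C\Big(\frac{R}{r'-r}\Big)^{n}R^{n-\theta(p+1)},\qquad R\leq r<r'\leq2R.
\end{equation}
Choose $q\in(0,1)$ with $\kappa q^{-n}<1$, and apply \eqref{hole} successively to the radii $r_{i}=(2-q^{i})R$, $i\geq0$. For every $k$,
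\[
E(R)\leq\kappa^{k}E(2R)+CR^{n-\theta(p+1)}\sum_{i=0}^{k-1}(\kappa q^{-n})^{i}.
\]
Since $E(2R)<\infty$, letting $k\to\infty$ gives $E(R)\leq CR^{n-\theta(p+1)}$. The right-hand side tends to $0$ as $R\to\infty$, which contradicts $u\not\equiv0$.

Theorem \ref{T2} is proved, and Theorem \ref{T1} follows from it by Lemma \ref{L1}.

\section{Proof of Theorem \ref{T3}}

By Lemma \ref{L1}, it is enough to treat \eqref{IE}. We keep the notation of Section 2. Now $\frac{2p}{p+1}=1+\frac{\alpha}{n}$ and $E_{\infty}:=\int_{M}u^{p+1}<\infty$. Take $r=R$ and $r'=2R$, so that $L=1$. Write $w_{R}$, $A_{c}^{R}$ and $D_{R}$ for the corresponding $w$, $A_{c}$ and $D$. As $R\to\infty$, $w_{R}$ increases to $f$, and $A_{c}^{R}$ increases to the set $\Omega_{c}:=\{f>c\}$, which has finite volume.

\textbf{\emph{Step 1.}} We show that $D_{R}\to0$. Let $x,x'\in B_{2R}$ and $4R^{2}\leq t\leq8R^{2}$. By (a) and (b), $H_{2R^{2}}(x',y)\leq CH_{t}(x,y)$ for all $y$. Hence
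\[
\Lambda(R)\leq C\int_{4R^{2}}^{\infty}t^{\gamma-1}P_{t}f(x)\,dt\qquad\text{for every }x\in B_{2R},
\]
and so
\[
\omega(R)\leq C\int_{M}f(x)\int_{4R^{2}}^{\infty}t^{\gamma-1}P_{t}f(x)\,dt\,dx.
\]
This tends to $0$ by dominated convergence, because $\int fu=E_{\infty}<\infty$. By monotone convergence, $\int w_{R}K_{R}w_{R}\to E_{\infty}$. Therefore \eqref{main} gives $\limsup_{R\to\infty}D_{R}\leq\eps(1+\frac{\alpha}{n})E_{\infty}$ for every $\eps\in(0,1)$.

\textbf{\emph{Step 2.}} We pass to the limit in \eqref{D}. Fix $c$ with $\Omega_{c}\neq\emptyset$, and let $\tau^{R}:=\tau_{A_{c}^{R}}$. By \eqref{sigma}, $\Delta\tau^{R}$ is a measure of total variation at most $2|\Omega_{c}|$. Hence $\|P_{t}\tau^{R}-\tau^{R}\|_{L^{1}}\leq2t|\Omega_{c}|$. Since $\tau^{R}=0$ outside $\Omega_{c}$,
\[
\int_{M}\tau^{R}\,P_{t}\one_{M\setminus\Omega_{c}}=\int_{M\setminus\Omega_{c}}P_{t}\tau^{R}\leq2t|\Omega_{c}|.
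\]
As $|M|=\infty$, we have $|B_{\ell}|\geq2|\Omega_{c}|$ for all large $\ell$. For such $\ell$, (a) and (b) give $P_{\ell^{2}}\one_{M\setminus\Omega_{c}}\geq C^{-1}$ in $B_{\ell}$. Thus the increasing limit $\tau_{\Omega_{c}}:=\lim_{R\to\infty}\tau^{R}$ satisfies
\[
\int_{B_{\ell}}\tau_{\Omega_{c}}\leq C\ell^{2}|\Omega_{c}|\qquad\text{for all large }\ell.
\]
In particular, $\tau_{\Omega_{c}}$ is finite almost everywhere, and $P_{t}\tau_{\Omega_{c}}$ is locally bounded.

Define $a,U,V$ by \eqref{aUV} with $A=\Omega_{c}$. Then $a>0$. By \eqref{mom} and dominated convergence, the functions associated with $A_{c}^{R}$ are locally uniformly bounded for $t>0$ and converge pointwise to $a,U,V$. By interior parabolic estimates, they converge locally with all derivatives. So $(a,U,V)$ solves \eqref{sys}, and $Q_{A_{c}^{R}}\to Q_{\Omega_{c}}\geq0$ locally uniformly. Fatou's lemma and Step 1 now give
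\[
\int_{0}^{\infty}t^{\gamma-1}\int_{0}^{\infty}\!\!\int_{0}^{\infty}\!\!\int_{\Omega_{c'}}Q_{\Omega_{c}}(x,\tau_{\Omega_{c'}}(x),t)\,dx\,dc\,dc'\,dt=0.
\]
Consequently there is $c$ with $\Omega_{c}\neq\emptyset$ such that $Q:=Q_{\Omega_{c}}$ vanishes at some point $(x_{0},s_{0},t_{0})$ with $t_{0}>0$.

\textbf{\emph{Step 3.}} By \eqref{Boch} with $\eps=0$, $Q$ is a nonnegative supersolution of the heat equation on the connected manifold $M\times\R^{2}$. The strong maximum principle gives $Q\equiv0$ for $0<t<t_{0}$. Using \eqref{Boch} again, we see that the smooth vector field $\beta=(\nabla U/a)(\cdot,0,t_{0}/2)$ satisfies $\nabla\beta=-\frac1n\mathrm{Id}$ on $M$. The function $\phi:=\frac{n^{2}}{2}|\beta|^{2}$ then has $\nabla\phi=-n\beta$, so its Hessian equals the metric. By Tashiro's theorem \cite{Ta}, a complete manifold that carries such a function is isometric to $\R^{n}$. Theorem \ref{T3} is proved.

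\begin{thebibliography}{99}

\bibitem{BL} D. Bakry and M. Ledoux, \emph{A logarithmic Sobolev form of the Li-Yau parabolic inequality}, Rev. Mat. Iberoam. \textbf{22} (2006), 683--702.

\bibitem{Br} F. Brock, \emph{Continuous Steiner-symmetrization}, Math. Nachr. \textbf{172} (1995), 25--48.

\bibitem{CDM} G. Caristi, L. D'Ambrosio and E. Mitidieri, \emph{Representation formulae for solutions to some classes of higher order systems and related Liouville theorems}, Milan J. Math. \textbf{76} (2008), 27--67.

\bibitem{CM} G. Catino and D. D. Monticelli, \emph{Semilinear elliptic equations on manifolds with nonnegative Ricci curvature}, preprint, 2022.

\bibitem{CC} J. Cheeger and T. H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. \textbf{144} (1996), 189--237.

\bibitem{CDQ} W. Chen, W. Dai and G. Qin, \emph{Liouville type theorem for critical order Lane-Emden-Hardy equations in $\R^{n}$}, arXiv:1808.01581.

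\bibitem{CL} W. Chen and C. Li, \emph{Classification of solutions of some nonlinear elliptic equations}, Duke Math. J. \textbf{63} (1991), 615--622.

\bibitem{CLO} W. Chen, C. Li and B. Ou, \emph{Classification of solutions for an integral equation}, Comm. Pure Appl. Math. \textbf{59} (2006), 330--343.

\bibitem{CFP} G. Ciraolo, A. Farina and C. C. Polvara, \emph{Classification results, rigidity theorems and semilinear PDEs on Riemannian manifolds: a $P$-function approach}, preprint, 2024.

\bibitem{Da} E. B. Davies, \emph{Pointwise bounds on the space and time derivatives of heat kernels}, J. Operator Theory \textbf{21} (1989), 367--378.

\bibitem{FMM} M. Fogagnolo, A. Malchiodi and L. Mazzieri, \emph{A note on the critical Laplace equation and Ricci curvature}, J. Geom. Anal. \textbf{33} (2023).

\bibitem{GS} B. Gidas and J. Spruck, \emph{Global and local behavior of positive solutions of nonlinear elliptic equations}, Comm. Pure Appl. Math. \textbf{34} (1981), 525--598.

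\bibitem{Le} P. Le, \emph{The polyharmonic H\'enon-Lane-Emden conjecture}, arXiv:2611.02448.

\bibitem{LY} P. Li and S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. \textbf{156} (1986), 153--201.

\bibitem{Lin} C.-S. Lin, \emph{A classification of solutions of a conformally invariant fourth order equation in $\R^{n}$}, Comment. Math. Helv. \textbf{73} (1998), 206--231.

\bibitem{MWW} X.-N. Ma, T. Wu and W. Wu, \emph{Liouville theorem of the subcritical biharmonic equation on complete manifolds}, preprint, 2025.

\bibitem{MW} L. Mei and J. Wei, \emph{A proof of the fractional Lane-Emden conjecture}, arXiv:2610.10188.

\bibitem{NY} Q. A. Ng\^o and D. Ye, \emph{Existence and non-existence results for the higher order Hardy-H\'enon equation revisited}, arXiv:2007.09652.

\bibitem{OA} OpenAI, \emph{The subcritical H\'enon-Lane-Emden conjecture}, preprint, September 2026.

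\bibitem{SY} R. Schoen and S.-T. Yau, \emph{Lectures on Differential Geometry}, International Press, 1994.

\bibitem{Si} L. Simon, \emph{Schauder estimates by scaling}, Calc. Var. Partial Differential Equations \textbf{5} (1997), 391--407.

\bibitem{Ta} Y. Tashiro, \emph{Complete Riemannian manifolds and some vector fields}, Trans. Amer. Math. Soc. \textbf{117} (1965), 251--275.

\bibitem{WX} J. Wei and X. Xu, \emph{Classification of solutions of higher order conformally invariant equations}, Math. Ann. \textbf{313} (1999), 207--228.

\end{thebibliography}

\end{document}
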